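\documentclass[aps,prx,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}

\title{Symmetry Breaking and Exponentially Slow Relaxation\\
in the Two-Dimensional Quadratically Driven Bose--Hubbard Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the square Bose--Hubbard lattice with a uniform two-boson drive,
real nearest-neighbor hopping, and one- and two-boson losses spontaneously
breaks its $\mathbb Z_2$ symmetry. On an open set of parameters, at weak but
fixed nonlinearity, the infinite lattice has at least three steady states: two
bright states of opposite sign and a state close to the vacuum. On an
$L\times L$ torus, the relaxation time grows at least exponentially with $L$.
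The proof uses a Gaussian estimate that ties exact quantum trajectories to the
mean-field equation, uniformly in time and lattice size. It then shows that
fronts between the vacuum and a bright state move in opposite senses along the
axes and the diagonals of the lattice, so that every minority domain is eroded.
For this model, order and diverging relaxation times had been inferred from
approximate theories and from simulations of finite arrays. Our results hold
for the full master equation and all sizes, in a narrow region near the
parametric threshold.
\end{abstract}

\maketitle

Whether a driven quantum system can retain a memory of its preparation in the
presence of losses is a basic question of nonequilibrium many-body physics. A
single Kerr parametric oscillator has two bright states of opposite sign, but
quantum fluctuations eventually switch one into the other. In a lattice, the
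oscillators may protect each other. The switching time then diverges with the
size and the thermodynamic limit has several steady states, which is the
signature of a dissipative phase transition~\cite{Minganti}.

The quadratically driven Bose--Hubbard lattice is the standard setting for this
question. Its ordered phase was predicted in mean-field theory~\cite{Savona}
and examined with corner-space renormalization~\cite{Rota} and Gaussian
trajectories~\cite{Verstraelen}. Tosca, Carnazza, Giacomelli and
Ciuti~\cite{Tosca} introduced a variational multi-Gaussian method, computed
relaxation rates on lattices of up to $12\times12$ sites, and inferred by
finite-size scaling that the Liouvillian gap closes. Their method has since
been applied to three-boson driving~\cite{Potts}, and analytical gradients have
brought it to $14\times14$ sites~\cite{Goutte}. These calculations extrapolate
from finite lattices and rely on an ansatz. An exact solution is available when
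the interaction is global~\cite{Roberts}. For on-site interactions, we know of
no earlier proof that the ordered phase exists.

Two difficulties stand in the way. First, semiclassical theorems for Lindblad
dynamics~\cite{HRR,Li} give errors that grow with time and are not uniform in
the number of modes, so they cannot detect a phase. Second, the steady state is
not a known Gibbs state to which the Peierls argument could be applied. The
usual replacement is Toom's mechanism, in which moving walls remove minority
domains~\cite{Toom,Bennett}. It underlies several engineered classical and
quantum models~\cite{Kazemi,Lake}. Here, however, inversion and $\mathbb Z_2$
symmetry force a flat wall between the two bright states to have zero velocity
(see the symmetry analysis in Ref.~\cite{Huse}).

In this work, we overcome both difficulties without adding any term to the
master equation of Ref.~\cite{Tosca}. We prove that, on an open set of
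parameters, the relaxation time of the $L\times L$ lattice is at least
$e^{cNL}$, where $N=\gamma/U$ is the ratio of loss to nonlinearity, and that
the infinite lattice has three distinct steady states (Theorem~\ref{thm}). The
key is a regime in which the vacuum is also stable. We show that the vacuum
invades a bright region through fronts normal to the axes, whereas the bright
state invades the vacuum through fronts normal to the diagonals. A droplet of
the wrong sign is therefore first replaced by vacuum, which is then removed in
turn. Orientation-dependent equistability of this kind was found by Liu, Guo
and Evans in the classical quadratic contact process~\cite{Liu}, and erosion
level by level is studied for cellular automata in Ref.~\cite{GacsTorma}.

The paper proceeds as follows. Section~\ref{sec:model} defines the model and
Section~\ref{sec:track} connects its quantum trajectories to the mean-field
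equation. In Section~\ref{sec:amp} we derive an amplitude equation, whose
fronts are analyzed in Section~\ref{sec:fronts}. Section~\ref{sec:erosion}
turns these fronts into a local erosion rule. Section~\ref{sec:main} contains
the main theorem, and Section~\ref{sec:concl} discusses its scope. The
Appendices complete the proofs.

\section{Open quantum dynamics of the lattice}\label{sec:model}

On a periodic $L\times L$ lattice with $L\ge3$, the density matrix obeys
\begin{align}
\partial_t\hat\rho&=\mathcal L\hat\rho=-\ii[\hat H,\hat\rho]
+\sum_j\big(\gamma\,\mathcal D[\hat a_j]+\eta\,\mathcal D[\hat a_j^2]\big)\hat\rho,
\label{eq:lindblad}\\
\hat H&=\sum_j\Big[-\Delta\,\hat a_j^\dagger\hat a_j
+\frac U2\hat a_j^{\dagger2}\hat a_j^2+\frac G2\hat a_j^{\dagger2}
+\frac{G^*}2\hat a_j^2\Big]
-\frac J4\sum_{\langle j,j'\rangle}\big(\hat a_j^\dagger\hat a_{j'}+\mathrm{h.c.}\big),
\end{align}
with $\mathcal D[\hat\Gamma]\hat\rho=\hat\Gamma\hat\rho\hat\Gamma^\dagger
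-\frac12\{\hat\Gamma^\dagger\hat\Gamma,\hat\rho\}$ and real $J$. The dynamics is
invariant under $\hat a_j\to-\hat a_j$. The phase of $G$ is a gauge choice, and
we write
\begin{equation}
\gamma=1,\qquad U=1/N,\qquad \eta=h/N,\qquad G=\ii g,\qquad h,g>0 .
\end{equation}
For the scaled field $\hat\alpha_j=\hat a_j/\sqrt N$, the mean-field equation is
\begin{equation}
\dot\alpha_j=F_j(\alpha)=\big(\ii\Delta-\tfrac12\big)\alpha_j+g\bar\alpha_j
+\frac{\ii J}4\sum_{j'\sim j}\alpha_{j'}-(h+\ii)|\alpha_j|^2\alpha_j .
\label{eq:mf}
\end{equation}
We take as initial state a product of coherent states of amplitude
$\sqrt N\alpha^0$, where $\alpha^0$ is a uniform stationary solution of
Eq.~\eqref{eq:mf}. Distances between sites are measured in the maximum norm.
The positive constants $c$ and $C$ may change from line to line, but never
depend on $L$, $N$ or $t$.

\section{Gaussian tracking of quantum trajectories}\label{sec:track}

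Monitoring the loss channels does not change the averaged state
$\hat\rho(t)$~\cite{Wiseman}. Heterodyne detection of the one-boson loss gives
the records $dW_j=\langle\hat a_j\rangle dt+d\beta_j$. Here
$\langle\cdot\rangle$ is the expectation in the conditional state and the
$\beta_j$ are independent complex Wiener processes with $|d\beta_j|^2=dt$. We
feed the records to a classical observer, in the sense of control
theory~\cite{Luenberger}:
\begin{equation}
d\zeta_j=\big[F_j(\zeta)-K(1+\vartheta_j)\zeta_j\big]dt+\frac{K}{\sqrt N}\,dW_j,
\qquad \zeta_j(t)=\alpha^0\ \text{ for }t\le0 .
\label{eq:observer}
\end{equation}
The constant $K$ is a gain, and $\vartheta_j=\vartheta(|\zeta_j|^2)\ge0$ is a
confining term that acts only at large amplitude. Both are fixed in
Appendix~\ref{app:gauss}. The observer is a tool of the proof and does not act
on the lattice. The number of quanta that separate the conditional state from
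the coherent state centered on the observer is
$\hat n_j=N(\hat\alpha_j-\zeta_j)^\dagger(\hat\alpha_j-\zeta_j)$.

Choose a time grid $t_n=t_0+nT_0$. The \emph{cell} $(j,n)$ consists of the site
$j$ and the interval $[t_{n-1},t_n]$. Given $R$ and $\delta$, a cell is
\emph{regular} if, for all $t,t'$ in its interval,
\begin{equation}
|\zeta_j(t)|\le R,\qquad
\Big|\zeta_j(t')-\zeta_j(t)-\int_t^{t'}F_j(\zeta)\,dt''\Big|\le\delta .
\label{eq:regular}
\end{equation}

\begin{proposition}\label{prop:track}
Fix $(\Delta,J,g,h)$ and $\alpha^0$. There are $K$, $\vartheta$ and $R$ such
that, for any $T_0,\delta>0$ and all sufficiently large $N$, every finite set
$\mathcal S$ of cells satisfies
\begin{equation}
\mathbb P(\text{all cells of }\mathcal S\text{ are irregular})\le e^{-cN|\mathcal S|}.
\label{eq:sparse}
\end{equation}
Moreover $\mathbb E\langle\hat n_j\rangle\le C$, and every moment of the
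quadratures of $\hat\alpha_j$ in $\hat\rho(t)$ is bounded. All these bounds are
uniform in $L$, $t$ and $t_0$.
\end{proposition}

The proof, in Appendix~\ref{app:gauss}, follows the expectation of a Gaussian
operator centered on $\zeta$. No Gaussian assumption is made on the state, and
the ratio $U/\eta$ is arbitrary.

\section{Dynamical equation near threshold}\label{sec:amp}

Let $\epsilon>0$ be small, $D=\epsilon^{-1/10}$ and $r\in(\frac14,\frac12)$.
For $s>0$, let $\mathcal P_s$ be the open ball of radius $s^5$ in the space of
parameters $(\Delta,J,g,h)$, centered on the point given by
\begin{equation}
\Delta+J=\frac{s^2}{2\epsilon},\qquad J=-4\epsilon Ds^2,\qquad
g=\frac12+s^4\Big(\frac1{4\epsilon^2}-r\Big),\qquad
h=s^2\Big(\frac1\epsilon-1-r\Big).
\label{eq:params}
\end{equation}
We will fix $\epsilon$ and $r$ first, then take $s$ small, and finally take $N$
large. As $s\to0$, the field $x=\re\alpha/s$ evolves in the slow time
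$\tau=s^4t$ according to
\begin{equation}
\partial_\tau x=\Phi(x)=f_r(x)+\Lambda x-\epsilon\big(x^2\Lambda x+\Lambda x^3\big)
-\epsilon^2\Lambda^2x,\qquad f_r(x)=x(1-x^2)(x^2-r).
\label{eq:amp}
\end{equation}
Here $\Lambda=D\nabla^2$, $\nabla^2$ is the lattice Laplacian, and powers of
$x$ are taken site by site. This is a lattice relative of the nonvariational
Swift--Hohenberg equations of nonlinear optics~\cite{Kozyreff}. Its stable
uniform states are $0$ and $\pm1$.

We call a solution on $\mathbb Z^2$ \emph{ancient} if it is bounded and defined
for all times up to some final time. To bound the supremum of an ancient
solution, we may assume that it is attained: translate the solution along a
maximizing sequence and take a limit by the Arzel\`a--Ascoli theorem. At the
maximum, the time derivative is nonnegative.

\begin{lemma}\label{lem:amp}
Let $s\to0$ along a sequence, with parameters in $\mathcal P_s$, and consider
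ancient solutions of Eq.~\eqref{eq:mf} on $\tau\le T$. A subsequence of
$\re\alpha/s$ converges locally uniformly to a solution of Eq.~\eqref{eq:amp}
with $|x|\le2$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha'+\ii\alpha''$ and
$\Omega=\Delta+J-|\alpha|^2+\frac J4\nabla^2$. Then
\begin{equation}
\dot\alpha'=\big(g-\tfrac12-h|\alpha|^2\big)\alpha'-\Omega\alpha'',\qquad
\dot\alpha''=-\big(g+\tfrac12+h|\alpha|^2\big)\alpha''+\Omega\alpha'.
\label{eq:quad}
\end{equation}
Let $M=\sup|\alpha|$ and $M''=\sup|\alpha''|$. Evaluating the derivatives of
$|\alpha''|$ and $|\alpha|^2$ at their maxima gives
\[
M''\le(|\Delta|+|J|+M^2)M,\qquad hM^4\le(g-\tfrac12)M^2+2|J|MM''.
\]
Hence $(h-2|J|)M^2\le g-\frac12+2|J|(|\Delta|+|J|)=O(s^4)$. Since
$h-2|J|\ge s^2$ for small $\epsilon$, we obtain $M=O(s)$ and $M''=O(s^3)$.

Thus $x=\alpha'/s$, $y=\alpha''/s^3$ and $\partial_\tau x$ are bounded. Along a
subsequence, $x$ converges locally uniformly and $y$ weakly. The limit of
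Eq.~\eqref{eq:quad} is
\[
y=\Omega_0x,\qquad
\partial_\tau x=\Big[\frac1{4\epsilon^2}-r-\Big(\frac1\epsilon-1-r\Big)x^2\Big]x-\Omega_0y,
\qquad \Omega_0=\frac1{2\epsilon}-x^2-\epsilon\Lambda .
\]
Expanding $\Omega_0^2x$ gives Eq.~\eqref{eq:amp}. Finally, $m=\sup|x|$
satisfies $0\le f_r(m)+16\epsilon Dm^3+64\epsilon^2D^2m$, which excludes
$m\ge2$ because $\epsilon D$ is small.
\end{proof}

A uniform stationary solution with $|\alpha|^2=s^2p>0$ exists when
$g^2=(\frac12+hs^2p)^2+(\Delta+J-s^2p)^2$. After division by $s^4$, this
condition tends to $(1-p)(p-r)=0$. The simple root $p=1$ persists for small
$s$. It gives two bright solutions $\pm\alpha^*$, with $\re\alpha^*/s\to1$
because $M''=O(s^3)$.

\section{Orientation-dependent fronts}\label{sec:fronts}

Set $\chi=(3D)^{-1/2}$ and consider a planar profile
$x_j=\varphi(\chi\,\bm n\cdot j)$, where $\bm n$ is a unit vector. On such
profiles, $\Lambda$ is a symmetric difference operator with the expansion
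\begin{equation}
\Lambda=\tfrac13\big[\partial_z^2+\sigma\,\partial_z^4+O(\chi^4)\big],\qquad
\sigma=\frac{\chi^2}{12}\,(n_1^4+n_2^4).
\label{eq:sigma}
\end{equation}
The Maxwell point is the value of $r$ at which a front from $0$ to $1$ is at
rest. In a gradient system it is fixed by the equality of two potentials, and
cannot depend on $\bm n$. Here it does.

\begin{proposition}\label{prop:front}
For small $\epsilon$ and each $\bm n$, there are a number
$r_{\bm n}=\frac13+O(\epsilon)$ and a profile $\varphi_{\bm n}$, increasing
from $0$ to $1$ with derivatives bounded uniformly in $\epsilon$, such that
$\Phi(\varphi_{\bm n})=O(\epsilon^5)$ uniformly when $r=r_{\bm n}$. For the
diagonal and axis directions,
\begin{equation}
r_{\rm diag}-r_{\rm ax}=\frac{\epsilon^3\chi^2}{315}\,[1+o(1)] .
\label{eq:split}
\end{equation}
\end{proposition}

\begin{proof}
Appendix~\ref{app:front} constructs $\varphi=\varphi_{\bm n}$ and $r_{\bm n}$ by
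truncating power series in $\epsilon$ and $\chi^2$. Here we determine
$r_{\bm n}$. For profiles with limits at $\pm\infty$, the form
$\int u'\Lambda v\,dz$ is antisymmetric in $u$ and $v$. Indeed, integration by
parts gives $\int u'(z)[u(z+b)+u(z-b)-2u(z)]\,dz=0$ for every shift $b$. We
write $\mathcal B_{pq}=\int(\varphi^p)'\Lambda\varphi^q\,dz=-\mathcal B_{qp}$.

With $v=\varphi-\epsilon\varphi^3$, the right-hand side of Eq.~\eqref{eq:amp} is
\[
\Phi(\varphi)=f_r(\varphi)+(1-\epsilon\varphi^2)\Lambda v
-\epsilon^2\big(\varphi^2\Lambda\varphi^3+\Lambda^2\varphi\big).
\]
Multiply by $m(\varphi)\varphi'$, where
$m(x)=(1-3\epsilon x^2)/(1-\epsilon x^2)=1-2\epsilon x^2+O(\epsilon^2)$, and
integrate. The second term gives $\int v'\Lambda v=0$. In the last term the
leading part also vanishes, since $\mathcal B_{33}=0$ and
$\int(\Lambda\varphi)'\Lambda\varphi=0$. Therefore
\begin{equation}
\int_0^1f_{r_{\bm n}}(x)\,m(x)\,dx=-2\epsilon^3I+O(\epsilon^4),\qquad
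I=\int\varphi^2\varphi'\big(\varphi^2\Lambda\varphi^3+\Lambda^2\varphi\big)dz .
\label{eq:maxwell}
\end{equation}
It suffices to evaluate $I$ at order $\epsilon^0$ of the series. There
Eq.~\eqref{eq:maxwell} gives $r_{\bm n}=\frac13$, and
$\Lambda\varphi=\frac13\varphi-\frac43\varphi^3+\varphi^5$. Consequently
\[
I=\tfrac15\mathcal B_{53}+\tfrac19\mathcal B_{31}+\tfrac13\mathcal B_{35}
=-\tfrac2{15}\mathcal B_{53}+\tfrac19\mathcal B_{31}.
\]
The term $\mathcal B_{31}=-\int_0^13x^2f_{1/3}\,dx$ does not depend on $\bm n$.
Appendix~\ref{app:front} shows that
$\mathcal B_{53}=\mathrm{const}+\sigma/14+O(\chi^4)$, so
$I=\mathrm{const}-\sigma/105+O(\chi^4)$. The left-hand side of
Eq.~\eqref{eq:maxwell} is affine in $r_{\bm n}$, with slope
$-\frac14+O(\epsilon)$. Hence
\[
r_{\bm n}=\bar r(\epsilon)-\tfrac8{105}\,\epsilon^3\sigma+O(\epsilon^3\chi^4+\epsilon^4),
\]
where $\bar r$ is independent of $\bm n$. Since
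$\sigma_{\rm ax}-\sigma_{\rm diag}=\chi^2/24$, Eq.~\eqref{eq:split} follows.
\end{proof}

From now on we fix
\begin{equation}
r=\tfrac12(r_{\rm diag}+r_{\rm ax}),\qquad
d=\tfrac12(r_{\rm diag}-r_{\rm ax})\asymp\epsilon^{31/10}.
\end{equation}
Let $\phi_1(z)=-\varphi_{\rm ax}(-z)$, which increases from $-1$ to $0$, with
direction $\bm n_1=(1,0)$. Let $\phi_2=\varphi_{\rm diag}$, which increases
from $0$ to $1$, with direction $\bm n_2=(1,1)/\sqrt2$. Since $\Phi$ is odd and
affine in $r$, both satisfy
\begin{equation}
\Phi(\phi_l)=d\,|\phi_l|(1-\phi_l^2)+O(\epsilon^5),\qquad l=1,2 .
\label{eq:push}
\end{equation}
Both fronts are thus pushed toward larger values of $x$.

\section{Erosion of domains}\label{sec:erosion}

Equation~\eqref{eq:amp} does not preserve the order of solutions, because
$-\epsilon^2\Lambda^2$ couples second neighbors with a negative sign. The
violation is, however, smaller than the margin $d$.

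\begin{lemma}\label{lem:comp}
Fix $0<c_1<c_2$ and let $\epsilon$ be small. Let $x$ solve Eq.~\eqref{eq:amp},
and let $S$ satisfy $c_1d\le\Phi(S)-\partial_\tau S\le c_2d$ at every site,
with $|x|,|S|\le3$. If $x\ge S$ at $\tau=0$, then $x\ge S$ at all later
multiples of $\tau_0=4\epsilon^2$.
\end{lemma}

The proof is in Appendix~\ref{app:comp}. We apply the lemma to lowered and
moving fronts, in the spirit of Fife and McLeod~\cite{Fife}. Lowering a front
by a constant $\nu'$ adds $-\nu'f_r'(\phi_l)+O(\nu'^2+\epsilon\nu')$ to
Eq.~\eqref{eq:push}. Now $-f_r'\ge\frac14$ near $0$ and $\pm1$, and elsewhere
$|\phi_l|(1-\phi_l^2)$ is bounded below. We can therefore choose $\nu$ as a
small fixed multiple of $d$ so that
\begin{equation}
2c_1d\le\Phi(\phi_l-\nu')\le c_2d\qquad\text{for }\nu/4\le\nu'\le\nu,
\label{eq:margin}
\end{equation}
with $c_1,c_2$ independent of $\epsilon$. We fix $\epsilon$ small enough for
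all the preceding statements and for $\nu<\frac18$. Define
\begin{equation}
\theta_0=-1-\nu/4,\quad\theta_1=-\nu/2,\quad\theta_2=1-\nu,\qquad
\ell_1(j)=j_1,\quad\ell_2(j)=j_1+j_2 .
\end{equation}
The \emph{erosion rule} for a field $x$ is the following statement, for both
signs, for $l=1,2$ and for every site $j$:
\begin{quote}
Suppose that, at $\tau=0$, $x_{j'}\ge\theta_l$ whenever
$\pm\ell_l(j'-j)\ge1$. If $l=2$, suppose also that $x_{j'}\ge\theta_1$ for all
$j'$. Then $x_j>\theta_l$ at $\tau=T$.
\end{quote}

\begin{proposition}\label{prop:rule}
There are $T$ and $s_0$ with the following property. For $s<s_0$, parameters in
$\mathcal P_s$ and $T_0=T/s^4$, there are an integer $k\ge1$ and $\delta>0$
such that $\re\zeta/s$ and $-\re\zeta/s$ obey the erosion rule at the site $j$
between $t_{n-1}$ and $t_n$, provided all cells $(j',n')$ with $|j'-j|\le k$
and $n-k<n'\le n$ are regular. The hypotheses of the rule are needed only for
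$|j'-j|\le k$.
\end{proposition}

\begin{proof}
\emph{Amplitude equation.} Let $x$ be an ancient solution with $|x|\le2$.
Consider the uniform function that solves
$\partial_\tau S=f_r(S)-f_r(-1-\nu/8)$ with $S(0)=-2$. It increases to
$-1-\nu/8$, and its residual is of order $d$. Starting it sufficiently far in
the past, Lemma~\ref{lem:comp} shows that $x\ge\theta_0$ at all times. In both
cases $l=1,2$, we thus have $x\ge\theta_{l-1}$ everywhere at $\tau=0$.

Put $\nu_1=\nu/2$, $\nu_2=\nu$ and
\[
S_{j'}(\tau)=\phi_l\big(\pm\chi\,\bm n_l\cdot(j'-j)-z_0+v_0\tau\big)
-\nu_l\Big(1-\frac\tau{2T}\Big).
\]
By Eq.~\eqref{eq:margin}, Lemma~\ref{lem:comp} applies if $v_0$ is a small
positive multiple of $d$ and $T$ is large. At $\tau=0$ we have
$S<\phi_l(+\infty)-\nu_l=\theta_l$ everywhere. Since
$\phi_l(-\infty)-\nu_l=\theta_{l-1}-\nu_l/2$, a large $z_0$ ensures
$S<\theta_{l-1}$ on the half-plane $\pm\ell_l(j'-j)\le0$. Hence $x\ge S$
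initially. Taking for $T$ a large multiple of $\tau_0$, we obtain
$x_j(T)\ge\phi_l(v_0T-z_0)-\nu_l/2>\theta_l$.

\emph{Mean-field equation.} The hypotheses of the rule are closed inequalities
and its conclusion is strict. If ancient solutions of Eq.~\eqref{eq:mf}
violated it along a sequence $s\to0$, the limit in Lemma~\ref{lem:amp} would
violate it too. It therefore holds for all ancient solutions when $s<s_0$.

\emph{Observer.} Fix the parameters, and hence $R$. Suppose that the claim
fails for every $k$ with $\delta=1/k$. Extend the counterexamples periodically
to $\mathbb Z^2$ and translate them to the origin. By Eq.~\eqref{eq:regular}
and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to
an ancient solution of Eq.~\eqref{eq:mf} bounded by $R$. This solution violates
the rule, a contradiction. The argument applies equally to $-\zeta$, because
$F$ is odd.
\end{proof}

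\section{Steady states and slowing down of relaxation}\label{sec:main}

We reduce $s_0$, if necessary, so that $\re\alpha^*/s\ge\theta_2$. Let
$\hat\rho_+(t)$, $\hat\rho_-(t)$ and $\hat\rho_0(t)$ be the solutions of
Eq.~\eqref{eq:lindblad} with $\alpha^0=\alpha^*$, $-\alpha^*$ and $0$. Let
$P_+$, $P_-$ and $P_0$ denote the probabilities, in these states, for a
measurement of the local quadrature
$\hat X_j=(\hat a_j+\hat a_j^\dagger)/(2s\sqrt N)$.

\begin{theorem}\label{thm}
Let $s<s_0$ and $(\Delta,J,g,h)\in\mathcal P_s$. There are $c,C,N_0>0$ such
that the following hold for every $N\ge N_0$.

(a) For all $L\ge3$, all sites $j$ and all times $0\le t\le e^{cNL}$,
\begin{equation}
P_+\big(\hat X_j<\tfrac34\big)+P_-\big(\hat X_j>-\tfrac34\big)
+P_0\big(|\hat X_j|>\tfrac14\big)\le\frac CN .
\label{eq:main}
\end{equation}

(b) In the same range, $\|\hat\rho_+(t)-\hat\rho_-(t)\|_1\ge1$. Any relaxation
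law $\|\hat\rho_\pm(t)-\hat\rho_{\rm ss}\|_1\le Be^{-\lambda t}$ therefore has
$\lambda\le e^{-cNL}\ln(2B)$. The singular-value gap of the Liouvillian
satisfies
\begin{equation}
\inf_{\operatorname{Tr}\hat O=0}\frac{\|\mathcal L\hat O\|_1}{\|\hat O\|_1}\le4e^{-cNL}.
\label{eq:gap}
\end{equation}

(c) The infinite lattice has three linearly independent, translation-invariant
steady states $\omega_+,\omega_-,\omega_0$ that obey Eq.~\eqref{eq:main}. The
symmetry $\hat a_j\to-\hat a_j$ exchanges $\omega_+$ and $\omega_-$. Their
symmetric mixture has long-range order: its correlation between $\hat X_j$ and
$\hat X_{j'}$ is at least $\frac14$ for all $j\ne j'$.
\end{theorem}

In (c), a steady state is a consistent family of local density matrices, with
finite moments, in which $\mathcal L^\dagger\hat O$ has zero expectation for
every local polynomial $\hat O$ in the bosonic operators.

\begin{proof}
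(a) Choose the grid so that $t=t_n$ and $t_0\le0<t_1$.
Appendix~\ref{app:contour} derives from Propositions~\ref{prop:track} and
\ref{prop:rule} that, for $\alpha^0=\alpha^*$,
\begin{equation}
\mathbb P\big(\re\zeta_j(t)/s<\theta_2\big)\le e^{-cN}+C(1+t)L^2e^{-cNL}.
\label{eq:peierls}
\end{equation}
For $\alpha^0=0$, it gives the same bound for the events
$\pm\re\zeta_j(t)/s<\theta_1$. After reducing $c$, the right-hand side is at
most $C/N$ for $t\le e^{cNL}$. We also have
\[
\mathbb E\big\langle(\hat X_j-\re\zeta_j/s)^2\big\rangle
\le\frac{\mathbb E\langle\hat n_j\rangle+1/2}{s^2N}\le\frac CN .
\]
Chebyshev's inequality and $\nu<\frac18$ give Eq.~\eqref{eq:main} for $P_+$ and
$P_0$. The case of $P_-$ follows by symmetry.

(b) By (a), $\operatorname{Tr}[(\hat\rho_+-\hat\rho_-)\operatorname{sgn}\hat X_j]\ge1$
for large $N$. This proves the first two claims. Let $\hat O$ be the average of
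$\hat\rho_+-\hat\rho_-$ over $0\le t\le e^{cNL}$. Then $\|\hat O\|_1\ge1$,
while integration of the master equation gives
$\|\mathcal L\hat O\|_1\le4e^{-cNL}$.

(c) Average each of the three solutions over $0\le t\le L$. The moment bounds
of Proposition~\ref{prop:track} make the local density matrices relatively
compact in trace norm. Along a subsequence $L\to\infty$, they converge together
with all their moments. The expectation of $\mathcal L^\dagger\hat O$ in the
time average is $O(1/L)$, so the limits are steady. They inherit translation
invariance and Eq.~\eqref{eq:main}. The $3\times3$ matrix of their
probabilities for the events $\hat X_j\ge\frac34$, $\hat X_j\le-\frac34$ and
$|\hat X_j|\le\frac14$ is close to the identity, which proves independence.
Finally, Eq.~\eqref{eq:main} and the bound on fourth moments give
$\omega_\pm(\hat X_j\hat X_{j'})\ge\frac9{16}-CN^{-1/2}$.
\end{proof}

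The nonlinearity $U=\gamma/N$ stays fixed as $L\to\infty$, so each site holds a
finite mean number of bosons. For comparison, at $G=0$ the total boson number
decays at least as fast as $e^{-\gamma t}$, and the same initial states reach
the vacuum in a time of order $\ln(NL^2)$. Changing only the drive thus takes
the lattice from logarithmic to exponential relaxation times.

Equation~\eqref{eq:params} has $J<0$. For even $L$, the transformation
$\hat a_j\to(-1)^{j_1+j_2}\hat a_j$ reverses $J$ and leaves the other terms
unchanged. The theorem therefore also holds for $J>0$, the sign used in
Ref.~\cite{Tosca}, with staggered order.

\section{Conclusions and Outlook}\label{sec:concl}

We have shown that the quadratically driven Bose--Hubbard lattice has an
ordered phase in two dimensions. The divergence of the relaxation time, which
Ref.~\cite{Tosca} inferred from lattices of up to 144 sites, holds for the
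exact dynamics of this model, with an exponential lower bound at every size.
The proof also reveals that two bright phases and a dark one coexist on an open
set of parameters. For the equilibrium analogue, the Gibbs phase rule would
confine such coexistence to a surface.

The result has definite limits. The region $\bigcup_{s<s_0}\mathcal P_s$ is
narrow, the nonlinearity is weak, and we have not estimated $N_0$. The theorem
does not cover the point $U=40\gamma$ simulated in Ref.~\cite{Tosca}, and it
says nothing about critical exponents. At finite $L$, it bounds the relaxation
time and the singular-value gap. Since $\mathcal L$ is not normal, locating an
individual eigenvalue would require a further argument. In the infinite
lattice, the stationary solution is degenerate by part (c).

Proposition~\ref{prop:track} holds for all values of the mean-field parameters.
It therefore reduces the search for wider ordered regions to a classical
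question about fronts. Measuring front velocities along the axes and the
diagonals would be a natural use of multi-Gaussian simulations.

\appendix

\section{Gaussian moments of the tracking error}\label{app:gauss}

\subsection{Quantum trajectories}

We use the linear stochastic Schr\"odinger equation~\cite{Wiseman}
\[
d\psi=\Big[-\ii\hat H-\tfrac12\sum_j\big(\hat a_j^\dagger\hat a_j
+\eta\,\hat a_j^{\dagger2}\hat a_j^2\big)\Big]\psi\,dt
+\sum_j\big(\hat a_j\,d\bar W_j+\sqrt\eta\,\hat a_j^2\,dW_j'\big)\psi .
\]
Under the reference measure, $W_j$ and $W_j'$ are independent complex and real
Wiener processes. The physical measure $\mathbb P$ has density $\|\psi\|^2$.

The unbounded operators cause no difficulty at fixed $L$ and $N$. Let
$\hat{\mathcal N}$ be the total boson number and $\varpi>1$. After factoring
out $\varpi^{\hat{\mathcal N}}$, the drive contributes to
$\mathcal L^\dagger\varpi^{\hat{\mathcal N}}$ a form of order
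$\hat{\mathcal N}+1$. The two-boson loss contributes at most
$-\eta(1-\varpi^{-2})(\hat{\mathcal N}^2/L^2-\hat{\mathcal N})$, and the
remaining terms are nonpositive. Hence
$\mathcal L^\dagger\varpi^{\hat{\mathcal N}}$ is bounded above by a multiple of
$\varpi^{\hat{\mathcal N}}$. The same holds, uniformly in $m$, after truncation
to $\hat{\mathcal N}\le m$. The difference between consecutive truncated
solutions is driven by a source supported on $\hat{\mathcal N}\ge m-1$, which
decays faster than any exponential in $m$. The truncations therefore converge
in mean square in every norm $\|\varpi^{\hat{\mathcal N}/2}\psi\|$. Their limit
defines $\psi$ and $\hat\rho(t)$. The operators used below, and their
derivatives in $\zeta$, are bounded forms in one of these norms, locally
uniformly in $\zeta$. It\^o's formula thus applies after localization.

\subsection{The Gaussian operator}

Take $\vartheta$ smooth and nondecreasing, equal to $0$ for $|\zeta|\le R_0$
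and to $A$ for $|\zeta|\ge2R_0$, where $A\ge1$ and $R_0\ge\max(1,|\alpha^0|)$.
Set $V_j=\int_0^{|\zeta_j|^2}\vartheta$, so that
$0\le V_j\le\vartheta_j|\zeta_j|^2$. Choose deterministic weights
$0<\lambda_j(t)\le1$, with $|\dot\lambda_j|\le\lambda_j$ and
$\lambda_{j'}\le3\lambda_j$ for neighboring sites. Let
$\kappa_j=\kappa\lambda_j$ with $0<\kappa\le1$, and define
\[
e_j=\alpha_j-\zeta_j,\qquad u_j=e_j-\vartheta_j\zeta_j,\qquad
w=\exp\Big[N\sum_j\kappa_j\big(|e_j|^2+V_j\big)\Big].
\]
Replacing $\alpha$ by $\hat\alpha$ in normal order gives the operator
\[
\hat w=\;:\!w\!:\;=e^{N\sum_j\kappa_jV_j}\,e^{\hat Z}\ge1,\qquad
\hat Z=\sum_j\ln(1+\kappa_j)\,\hat n_j .
\]
For a polynomial $P(\alpha,\bar\alpha)$, write
$\av P=\langle:\!Pw\!:\rangle/\langle\hat w\rangle$. This is the normally
ordered expectation of $P$ in the normalized state $\hat w^{1/2}\psi$, with
$e_j$ replaced by $(1+\kappa_j)^{-1/2}(\hat\alpha_j-\zeta_j)$. The commutator
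of this operator with its adjoint is at most $1/N$. Therefore, for $u=e_j$ or
$u=u_j$ and for polynomials $P,P'$ in $\alpha$ alone,
\begin{equation}
|\av{\bar PP'}|^2\le\av{|P|^2}\,\av{|P'|^2},\qquad
|\av{u^2}|\le\av{|u|^2}+\frac1N,\qquad
\av{|u|^4}\ge\av{|u|^2}^2-\frac{\av{|u|^2}}N .
\label{eq:cs}
\end{equation}

On normally ordered symbols, $\mathcal L^\dagger$ acts exactly as
\[
\sum_j\Big[F_j(\alpha)\partial_{\alpha_j}
+\frac{\Theta(\alpha_j)}{2N}\partial^2_{\alpha_j}\Big]+\mathrm{c.c.},
\qquad\Theta(\alpha)=g-(h+\ii)\alpha^2,
\]
as in the positive-$P$ representation~\cite{Drummond}. The It\^o covariation of
$\psi$ and $\zeta$ adds $K\alpha_j\partial_{\zeta_j}+\mathrm{c.c.}$ to the
generator of Eq.~\eqref{eq:observer} under the reference measure. Since
$\partial_{\alpha_j}\ln w=N\kappa_j\bar e_j$ and
$\partial_{\zeta_j}\ln w=-N\kappa_j\bar u_j$, the drift of
$\langle\hat w\rangle$ under $\mathbb P$ is
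$N\langle\hat w\rangle\sum_j\kappa_j\av{\Xi_j}$, where
\begin{align}
\Xi_j={}&2\re\big[\bar e_jF_j(\alpha)-\bar u_jF_j(\zeta)\big]
+\kappa_j\re\big[\bar e_j^2\Theta(\alpha_j)\big]-(2K-\kappa_jK^2)|u_j|^2\notag\\
&+\frac{\dot\lambda_j}{\lambda_j}\big(|e_j|^2+V_j\big)
+\frac{K^2}N\big(1+\vartheta_j+\vartheta_j'|\zeta_j|^2\big).
\label{eq:drift}
\end{align}

\subsection{Estimate of the drift}

Split $F=F^{\rm lin}+F^{\rm c}$, with $F^{\rm c}(\alpha)=-(h+\ii)|\alpha|^2\alpha$.
The linear part contributes
$2\re[\bar e_jF_j^{\rm lin}(e)+\vartheta_j\bar\zeta_jF_j^{\rm lin}(\zeta)]$.
Distinguishing the cases $|\zeta_{j'}|\le2R_0$ and $|\zeta_{j'}|>2R_0$, we have
$\vartheta_j|\zeta_j||\zeta_{j'}|\le2\vartheta_j|\zeta_j|^2+\vartheta_{j'}|\zeta_{j'}|^2$.
By Eq.~\eqref{eq:cs}, the linear part and the $\dot\lambda_j$ term together
contribute at most
\[
C_0\sum_j\kappa_j\big(\av{|e_j|^2}+\vartheta_j|\zeta_j|^2+1/N\big)
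\]
to $\sum_j\kappa_j\av{\Xi_j}$. Here $C_0$ depends only on $(\Delta,J,g,h)$. The
last term of Eq.~\eqref{eq:drift} is at most $C/N$. If $\kappa K\le1$, the
remaining terms are bounded, omitting the site index, by $\av p$ with
\[
p=2\re\big[\bar eF^{\rm c}(\alpha)-\bar uF^{\rm c}(\zeta)\big]
+\kappa_j\re\big[\bar e^2\Theta(\alpha)\big]-K|u|^2 .
\]
This polynomial has degree at most two in $\alpha$ and at most two in
$\bar\alpha$, so Eq.~\eqref{eq:cs} controls each of its monomials. We claim
that the constants can be chosen so that
\begin{equation}
\av p+(C_0+2)\big(\av{|e|^2}+\vartheta|\zeta|^2\big)\le-h\vartheta|\zeta|^4+C/N .
\label{eq:onesite}
\end{equation}
First take $R_0$ such that $hR_0^2\ge4(C_0+2)$.

\emph{Case $|\zeta|\ge2R_0$.} Discard $-K|u|^2$ and expand in $e$. The constant
term is $-2hA|\zeta|^4$, there is no linear term, and the quartic term is
$-(2+\kappa_j)h|e|^4$. The quadratic and cubic coefficients are $O(|\zeta|^2)$
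and $O(|\zeta|)$. Equation~\eqref{eq:cs} and Young's inequality give
$\av p+(C_0+2)\av{|e|^2}\le(C_1-2hA)|\zeta|^4$, with $C_1$ depending only on
$(\Delta,J,g,h)$. Taking $hA\ge2C_1$ proves Eq.~\eqref{eq:onesite}.

\emph{Case $|\zeta|\le2R_0$.} Expand in $u$, using $e=u+\vartheta\zeta$ and
$\alpha=u+(1+\vartheta)\zeta$. Put $E=h\vartheta(1+\vartheta)^3|\zeta|^4$, and
note that $E\ge h\vartheta^2$. With $A$ and $R_0$ now fixed, the constant term
is $-2E+O(\kappa\vartheta^2)$ and the linear coefficients are $O(\vartheta)$.
Apart from $-K|u|^2$, the quadratic and cubic coefficients are bounded. The
quartic term is $-(2+\kappa_j)h|u|^4$. For small $\kappa$, it follows that
\[
\av p\le-\tfrac32E-(K-C_2)\av{|u|^2}+C_2/N,
\]
with $C_2$ independent of $K$. By the choice of $R_0$, the second term on the
left of Eq.~\eqref{eq:onesite} is at most $2(C_0+2)\av{|u|^2}+E/2$. Taking
$K\ge C_2+2(C_0+2)$, and then $\kappa$ small, proves the claim.

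We conclude that
$\sum_j\kappa_j\av{\Xi_j}\le\sum_j\kappa_j(-2\av{|e_j|^2}-h\vartheta_j|\zeta_j|^4+C/N)$.
Since $2\kappa_j/(1+\kappa_j)\ge\ln(1+\kappa_j)\ge\kappa_j/2$,
\[
2N\sum_j\kappa_j\av{|e_j|^2}\ge
\frac{\langle\hat Ze^{\hat Z}\rangle}{\langle e^{\hat Z}\rangle}
\ge\langle\hat Z\rangle\ge\frac12\sum_j\kappa_j\langle\hat n_j\rangle .
\]
The middle inequality holds because two increasing functions of $\hat Z$ are
positively correlated. Set $Y_j=\langle\hat n_j\rangle+N\vartheta_j|\zeta_j|^4$.
Then $\langle\hat w\rangle\exp\int_0^t\sum_j\lambda_j(cY_j-C)\,dt'$ is a
nonnegative local supermartingale that starts at $1$. Hence
\begin{equation}
\mathbb E\Big[\langle\hat w\rangle_t\exp\Big(c\int_0^t\sum_j\lambda_jY_j\,dt'\Big)\Big]
\le\exp\Big(C\int_0^t\sum_j\lambda_j\,dt'\Big).
\label{eq:expmoment}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:track}}

With $\lambda_{j'}(t')=e^{-|j'-j|-|t'-t|}$, Eq.~\eqref{eq:expmoment} bounds
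$\mathbb E\langle(1+\kappa)^{\hat n_j}\rangle$ and $\mathbb Ee^{\kappa NV_j}$
uniformly. This gives all the stated moment bounds.

Next, Eq.~\eqref{eq:observer} can be written as
\[
d\zeta_j-F_j(\zeta)\,dt
=K\big(\langle\hat\alpha_j\rangle-\zeta_j-\vartheta_j\zeta_j\big)dt
+KN^{-1/2}d\beta_j .
\]
Suppose that, over the interval of a cell at $j$,
\begin{enumerate}
\item[(i)] the integrals of $Y_j$ and of $Y_{j'}$ at the four neighbors sum to
at most $\delta'N$;
\item[(ii)] the oscillation of $\beta_j$ is at most $\delta'\sqrt N$.
\end{enumerate}
Since $|\langle\hat\alpha_j\rangle-\zeta_j|^2\le\langle\hat n_j\rangle/N$, the
residual in Eq.~\eqref{eq:regular} is at most $K(\sqrt{T_0\delta'}+2\delta')$.
Moreover $|F_j(\zeta)|\le C(1+\sum_{j'}\vartheta_{j'}|\zeta_{j'}|^4)$, where
$j'$ runs over $j$ and its neighbors. Thus
$|\zeta_j(t)-\zeta_j(t')|\le C|t-t'|+o(1)$ as $\delta'\to0$. By (i),
$|\zeta_j|>2R_0$ only on a set of times of measure at most $\delta'$. For small
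$\delta'$, the cell is therefore regular with $R=2R_0+1$.

Given a set $\mathcal S'$ of cells, take
\[
\lambda_j(t)=\max_{(j',n)\in\mathcal S'}
\exp\big[-|j-j'|-\operatorname{dist}(t,[t_{n-1},t_n])\big].
\]
Then $\int\sum_j\lambda_j\,dt\le C|\mathcal S'|$. By Eq.~\eqref{eq:expmoment}
and Markov's inequality, (i) fails on all of $\mathcal S'$ with probability at
most $e^{(C-c\delta'N)|\mathcal S'|}$. Failures of (ii) are independent, and
each has probability at most $Ce^{-cN}$. If all cells of $\mathcal S$ are
irregular, one of the two conditions fails on at least half of them. Summing
over the $2^{|\mathcal S|}$ subsets proves Eq.~\eqref{eq:sparse} for large $N$.

\section{Front profiles}\label{app:front}

We look for an increasing profile with $\varphi'^2=q(\varphi)$. On functions of
$x=\varphi$, the operator $\partial_z^2$ becomes
$q\,\partial_x^2+\frac12q_x\partial_x$. The Taylor series of $\Lambda$ contains
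only powers of this operator. Expand
\[
q=\sum_{a,b\ge0}q_{ab}(x)\,\epsilon^a\chi^{2b},\qquad
r=\sum_{a,b\ge0}r_{ab}\,\epsilon^a\chi^{2b},\qquad
q_{00}=x^2(1-x^2)^2,\quad r_{00}=\tfrac13 .
\]
The leading order of $\Phi(\varphi)=0$ is satisfied. Suppose that the
coefficients found so far are even polynomials divisible by $q_{00}$. The next
equation is
\[
\tfrac16\partial_xq_{ab}-r_{ab}\,x(1-x^2)+g_{ab}(x)=0,
\]
where $g_{ab}$ is an odd polynomial determined by lower orders. It vanishes at
$x=1$, because each of its terms contains a factor $q_{a'b'}$ or
$\partial_xq_{a'b'}$. Choose $r_{ab}=4\int_0^1g_{ab}\,dx$ and $q_{ab}(0)=0$.
Then $q_{ab}$ is even and has double zeros at $0$ and $1$, so the induction
continues.

Truncate the series at $a+b<50$. Then $q=q_{00}[1+O(\chi^2)]$, and
$\varphi'=\sqrt{q(\varphi)}$ defines a profile that increases from $0$ to $1$
with uniformly bounded derivatives. By Taylor's theorem, its residual is
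$O(\chi^{100})=O(\epsilon^5)$.

It remains to compute $\mathcal B_{53}$ at order $\epsilon^0$ and to first
order in $\sigma$. The equation
$\varphi''+\sigma\varphi''''=-3f_{1/3}(\varphi)$ has the first integral
$q+\sigma(2\varphi'\varphi'''-\varphi''^2)=q_{00}$. Inserting
$\varphi'=x(1-x^2)$ in the correction gives
\[
q=q_{00}-\sigma\,x^2(1-x^2)^2(1-18x^2+21x^4)+O(\chi^4).
\]
One integration by parts yields
$\int(\varphi^5)'(\varphi^3)''dz=-15\int_0^1x^5q\,dx$. The coefficient of
$\sigma$ in this expression is
\[
\frac{15}2\int_0^1y^3(1-y)^2(1-18y+21y^2)\,dy
=\frac{15}2\Big(\frac1{60}-\frac{18}{105}+\frac{21}{168}\Big)=-\frac{25}{112}.
\]
For the fourth-derivative term, we use
$(\varphi^5)''=5x^5(5-12x^2+7x^4)$ and $(\varphi^3)''=3x^3(3-8x^2+5x^4)$ at
leading order:
\begin{align*}
\int(\varphi^5)'(\varphi^3)''''dz
&=-15\int_0^1x^7(5-12x^2+7x^4)(9-40x^2+35x^4)\,dx\\
&=-15\Big(\frac{45}8-\frac{308}{10}+\frac{718}{12}-\frac{700}{14}+\frac{245}{16}\Big)
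=\frac7{16}.
\end{align*}
With the factor $\frac13$ of Eq.~\eqref{eq:sigma}, the coefficient of $\sigma$
in $\mathcal B_{53}$ is $\frac13(\frac7{16}-\frac{25}{112})=\frac1{14}$.

\section{Approximate comparison principle}\label{app:comp}

We prove Lemma~\ref{lem:comp}. The difference $y=x-S$ satisfies
$\partial_\tau y=\mathcal M(\tau)y+\mathcal R$, where
$\mathcal R=\Phi(S)-\partial_\tau S$ and $\mathcal M$ is the Jacobian of $\Phi$
averaged between $S$ and $x$. Its diagonal entries are $O(D)$ and its
nearest-neighbor entries are $D[1+O(\epsilon)]$. Between sites two lattice
steps apart, its entries are $-\epsilon^2D^2m_{jj'}$, where
$m_{jj'}\in\{1,2\}$ counts the two-step paths. All other entries vanish.

Expand the propagator over a time $\tau_0=4\epsilon^2$ to second order in its
Dyson series. The diagonal and nearest-neighbor entries are positive. The
entries two steps apart are
\[
m_{jj'}D^2\Big[-\tau_0\epsilon^2+\frac{\tau_0^2}2\big(1+O(\epsilon)\big)\Big]
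=m_{jj'}D^2\epsilon^4\,[4+O(\epsilon)]>0 .
\]
The more distant entries are $O(\tau_0^2\epsilon^2D^3)$, and the remainder of
the series has $\ell^\infty$ operator norm $O(\tau_0^3D^3)$. The propagator is
thus a nonnegative matrix plus an error of norm $O(\tau_0\epsilon^4D^3)$. The
source contributes at least $\tau_0d\,[c_1-O(\tau_0D)c_2]\ge\tau_0c_1d/2$ at
each site. Since $|y|\le6$ and $\epsilon^4D^3=\epsilon^{37/10}=o(d)$, the
inequality $y(\tau)\ge0$ implies $y(\tau+\tau_0)\ge0$.

\section{Space-time contours}\label{app:contour}

We adapt Toom's argument~\cite{Toom}, in the form given by Berman and
Simon~\cite{Berman} and G\'acs~\cite{Gacs}, to erosion in two stages. The
additional step is to ensure that the same irregular cells are not counted
many times.

\subsection{Parents and contours}

Extend $\zeta$ periodically to $\mathbb Z^2$. A vertex $v=(j,n)$ is \emph{bad}
if $\re\zeta_j(t_n)/s<\theta_2$, and \emph{low} if $\re\zeta_j(t_n)/s<\theta_1$.
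It is \emph{marked} if its box in Proposition~\ref{prop:rule} contains an
irregular cell. Each box has a bounded number of cells, and each cell lies in a
bounded number of boxes. By Eq.~\eqref{eq:sparse}, any $m$ vertices that are
distinct on the torus are therefore all marked with probability at most $p^m$,
where $p=e^{-cN}$.

Take $\alpha^0=\alpha^*$, so that no vertex with $n\le0$ is bad. By
Proposition~\ref{prop:rule}, we can assign to each unmarked bad vertex $v$ two
\emph{parents} $p_\pm(v)$, at time $n-1$ and within distance $k$, as follows:
\begin{enumerate}
\item If $v$ is low, both parents are low and $\pm\ell_1(p_\pm(v)-v)\ge1$.
\item Otherwise, either both are bad and $\pm\ell_2(p_\pm(v)-v)\ge1$, or
$p_+(v)=p_-(v)$ is low.
\end{enumerate}
Marked vertices have no parents. An \emph{arrow} joins a vertex to a parent,
and a \emph{fork} joins the two parents of a vertex. Put $b=4k$.

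The following construction applies either to the low vertices, with
$\ell=\ell_1$, or to all bad vertices, with $\ell=\ell_2$. A \emph{cluster} at
time $n$ is a class of vertices at that time that are connected by arrows
through times at most $n$. A marked vertex forms a cluster by itself. A
\emph{node} is a cluster with two chosen vertices $v_\pm$, called its poles.
Its \emph{span} is $\ell(v_+-v_-)$. Starting from a vertex $v$, the root node
is the cluster of $v$, with both poles at $v$. Marked nodes are leaves.

For any other node $Q$, put $v'_\pm=p_\pm(v_\pm)$. A path of arrows from $v_+$
to $v_-$ stays in a single cluster of time $n-1$ between consecutive visits to
time $n$. At each such visit it passes between parents of one vertex. Hence
there is a chain of distinct clusters $Q_1\ni v'_+,\dots,Q_q\ni v'_-$ at time
$n-1$, each containing a parent of a vertex of $Q$, in which consecutive
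clusters are linked by forks. These clusters are the children of $Q$. The poles
$+$ and $-$ of a child are the vertices at which the chain enters and leaves
it. A fork changes $\ell$ by at most $b$, so
\[
\sum_{i=1}^q\operatorname{span}Q_i\ge\operatorname{span}Q+\operatorname{gain}Q-b(q-1),
\qquad\operatorname{gain}Q=\ell(v'_+-v_+)-\ell(v'_--v_-)\ge-b .
\]
Iterate until only leaves remain, and call the result the \emph{contour} of
$v$. Its nodes are distinct clusters, since two clusters with a common child
would be connected. By induction from the leaves, its poles, its forks and the
arrows $v_\pm\to v'_\pm$ form a connected graph containing $v$. If there are
$m$ leaves, then $\sum(q-1)=m-1$. The root and the leaves have zero span, so
summation gives
\begin{equation}
\sum_{Q\text{ not a leaf}}\operatorname{gain}Q\le b(m-1).
\label{eq:gain}
\end{equation}

\subsection{Density of marked vertices}

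In a contour of low vertices, every gain is at least $2$. By
Eq.~\eqref{eq:gain}, such a contour has at most $bm$ nodes.

Now consider the contour of a bad vertex, with $m$ leaves, and let $\mu$ be the
number of its nodes that have a low pole. If no child of $Q$ has a low pole,
then $v'_\pm$ are not low and $\operatorname{gain}Q\ge2$. At most $\mu$ nodes
have a child with a low pole, and their gains are at least $-b$.
Equation~\eqref{eq:gain} then bounds the number of nodes by $b(m+\mu)$.

To control $\mu$, visit these $\mu$ nodes in order of decreasing time. If the
current node $Q$ contains no node of a previously attached low contour, attach
the low contour of one of its low poles. The attached contours have disjoint
sets of leaves. Indeed, suppose that the new contour shared a leaf with an
earlier one. The earlier contour would have a node at the time of $Q$ that is
connected to this leaf by arrows through times no later than that of $Q$. That
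node would then lie in $Q$, contrary to the choice of $Q$.

Let $m_1$ be the total number of attached leaves. Each of the $\mu$ nodes
contains a node of an attached contour, and these $\mu$ nodes are disjoint.
Hence $\mu\le bm_1$. The union of all these contours is connected and has at
most $b(m+bm_1)+bm_1$ nodes. If it contains $m_*\ge\max(m,m_1)$ distinct marked
vertices, it therefore has at most $6b^2m_*$ vertices. Going around a spanning
tree gives a walk from $v$, with $\mathsf n\le12b^2m_*$ vertices, that visits
all of them. Each step moves by at most $2k$ in space and $1$ in time, so it
has at most $z=3(4k+1)^2$ possible values.

\subsection{Probability bound}

Let $\mathsf n_0=\lceil L/2k\rceil$. Along a walk with at most $\mathsf n_0$
vertices, distinct vertices remain distinct on the torus. A longer walk can be
covered by at most $2\mathsf n/\mathsf n_0$ pieces with $\mathsf n_0$ vertices
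each. One of these pieces visits at least $\mathsf n_0/(24b^2)$ distinct marked
vertices, and it starts at one of at most $nL^2$ positions. Summing over walks
and over their marked subsets, we obtain
\[
\mathbb P\big((j,n)\text{ is bad}\big)\le
\sum_{\mathsf n\ge1}(2z)^{\mathsf n}p^{\mathsf n/(12b^2)}
+nL^2(2z)^{\mathsf n_0}p^{\mathsf n_0/(24b^2)} .
\]
For large $N$, this is Eq.~\eqref{eq:peierls}. When $\alpha^0=0$, no vertex
with $n\le0$ is low. The same count, using only low contours, then bounds the
probability of $\re\zeta_j(t)/s<\theta_1$. Applying it to $-\zeta$ bounds the
probability of $-\re\zeta_j(t)/s<\theta_1$ and completes the proof.

\end{document}
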